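\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\scal}[1]{\langle#1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{Def*}{Definition}
\newtheorem*{rem*}{Remark}

\begin{document}

\title[Ground state localization for interacting electrons]
{Ground state localization for interacting electrons\\ via rare barriers and applications}
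\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that interacting lattice fermions in a one-dimensional random potential have an insulating ground state, at positive density and uniformly in the volume. This holds at strong disorder and, for repulsive interactions, at any disorder if the density is low. Correlations which transfer charge decay stretched exponentially, as does the dependence of the energy on a magnetic flux, and charge fluctuations are bounded. The interaction is fixed, and its repulsive part may have any strength and range. The Anderson--Hubbard model on a chain or a strip is included.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Does an Anderson insulator remain an insulator at zero temperature when its electrons interact? The question goes back at least to Fleishman and Anderson \cite{FA}. In one dimension, Giamarchi and Schulz \cite{GS} predicted that it does unless the interaction is sufficiently attractive. The standard example is the Anderson--Hubbard chain
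\begin{equation}\label{hubbard}
H=-t\sum_{x,a}(c_{x,a}^*c_{x+1,a}+c_{x+1,a}^*c_{x,a})
+\sum_x(\omega_x-\mu)n_x+U\sum_x n_{x\uparrow}n_{x\downarrow},
\end{equation}
with i.i.d.\ random variables $\omega_x$. To our knowledge, localization at positive density has not been proved for this model for any $U>0$.

Localization is known for a fixed number of particles \cite{AWa,CS} and in fixed energy intervals of the ferromagnetic XXZ chain \cite{EK}. Both are statements at zero density. At positive density there are results for models which reduce to free fermions \cite{KP,SW}, for the Hartree--Fock approximation \cite{MS}, and for electrons between impenetrable random walls \cite{KV}. Imbrie's diagonalization of a random spin chain \cite{Im} assumes a bound on level attraction. Closest to our subject is the work of Mastropietro \cite{Ma}, who proved exponential decay of ground state correlations for spinless fermions in a quasi-periodic potential, with weak hopping and weak interaction.

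The difficulty with \eqref{hubbard} is that the randomness acts on very little of Fock space. It does not distinguish between states with the same charge distribution. For instance, the spins of the singly occupied sites form a system with very small gaps, and its averaged correlations are expected to decay only like a power \cite{Fi}. A proof has to localize the charge without controlling these neutral degrees of freedom.

Boutet de Monvel, Naboko, Stollmann and Stolz \cite{BNSS} met a similar difficulty for one particle in a random potential which does not cover $\R^d$. They observed that the operator at full coupling has a gap at the relevant energies. Its Combes--Thomas bound takes over where spectral averaging is not available, and the averaging is then carried out globally.

We use this division of labor in Fock space. Long stretches of high potential occur by chance, and we call them barriers. A Combes--Thomas bound for the barriers reduces the problem to the integer charges of the cells between them. The potential does act on these charges, and a joint average over many couplings shows that they have few resonances. Unlike \cite{BNSS} we work with quadratic forms instead of fractional moments.

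\subsection{Results}

Let $\Lambda$ be a finite ring $\Z/|\Lambda|\Z$ with distance $|x-y|$. On the fermionic Fock space over $\ell^2(\Lambda;\mathbb C^M)$ we write
\[
n_x=\sum_{a=1}^M c_{x,a}^*c_{x,a},\qquad N_X=\sum_{x\in X}n_x,\qquad N=N_\Lambda ,
\]
and $\dd\Gamma$ denotes second quantization. We consider
\[
H=\dd\Gamma(h)+W,\qquad h=t+v,
\]
under the following assumptions. The chemical potential is part of $v$.

\begin{enumerate}[{(A}1)]
\item The hopping $t=(t_{xy})$ is non-random and self-adjoint, with $M\times M$ blocks. We have $t_{xy}=0$ for $|x-y|>r$ and $\sum_y\|t_{xy}\|\le\tau$ for all $x$, where $r\ge1$ and $\tau>0$.

\item The scalar potentials $v_x$ are independent, with densities $\rho_x$ such that $\sum_{i\in\Z}\sup_{[i,i+1]}\rho_x\le K$.

\item The interaction $W$ is non-random and self-adjoint, commutes with every $n_x$, and satisfies
\[
\sum_a c_{x,a}^*Wc_{x,a}\le n_xW\qquad\text{for all }x .
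\]
\end{enumerate}

Open chains and strips of any fixed cross section are covered by (A1). The inequality in (A3) says that removing a particle does not raise the interaction energy. It holds whenever $W$ is a function of the $n_x$ which is non-decreasing in each variable, and so for every repulsive pair interaction. Bounded attractive and exchange terms can be accommodated by a shift of $v$, see Section~\ref{sec:strong}.

The last assumption concerns only the one-particle operator. Let $h^I$ be the compression of $h$ to an interval $I$.

\begin{enumerate}[{(A}1)]
\addtocounter{enumi}{3}
\item There are $\kappa,\alpha,c_0>0$ such that
\[
\PP(h^I\ge\kappa)\ge c_0\ee^{-\alpha|I|}\qquad\text{whenever }|I|\le|\Lambda|/2 .
\]
Moreover $\zeta_0:=1-14\alpha/m>0$, where the Combes--Thomas rate $m>0$ is defined by $\tau(\cosh(mr)-1)=\kappa/2$.
\end{enumerate}

A \emph{ground state} is a normalized eigenvector for $E_0=\min\sigma(H)$ with a definite particle number. It need not be unique.

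Let $X$ be an interval with $|X|\le L$, and let $J_-$ and $J_+$ be the intervals of $L$ sites immediately to its left and right. We suppose that the three are disjoint. Put
\[
\Theta(X,L)=\sup|\scal{\psi,O\psi}| .
\]
The supremum is over all ground states $\psi$ and all operators $O$ with $\|O\|\le1$ which commute with $n_x$ for $x\in J_-\cup J_+$ and satisfy $[N_X,O]=qO$ for an integer $q\ne0$. Examples are $c_{x,a}^*c_{y,b}$ and $c_{x\uparrow}^*c_{x\downarrow}^*c_{y\downarrow}c_{y\uparrow}$, with $X=\{x\}$ and $L=|x-y|-1$.

\begin{thm}\label{T1}
Assume \emph{(A1)--(A4)} and let $0<\zeta<\zeta_0$. There is $L_0$ such that for all $L\ge L_0$ and all integers $1\le k\le L^{\zeta/2}$,
\begin{equation}\label{main}
\PP\bigl(\Theta(X,L)>\ee^{-L^\zeta/k}\bigr)\le L^{-k}.
\end{equation}
In particular, there is $C<\infty$ such that for all $x,y,a,b$,
\begin{equation}\label{mean}
\E\Bigl(\sup_\psi|\scal{\psi,c_{x,a}^*c_{y,b}\psi}|\Bigr)\le C\ee^{-|x-y|^{\zeta/2}} .
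\end{equation}
The constants depend only on $M,r,\tau,K,\kappa,\alpha,c_0,\zeta$. They do not depend on $\Lambda$ or $W$.
\end{thm}

We also verify two other standard criteria for an insulator. Let $E_0(\Phi)$ be the ground state energy with a flux $\Phi$ through the ring. This means that all hops across one fixed bond are multiplied by $\ee^{\pm\ii\Phi}$, according to their direction.

\begin{thm}\label{T2}
Under the assumptions of Theorem~\ref{T1}, and with constants depending on the same parameters, the following hold.
\begin{enumerate}[\rm(a)]
\item For $L=|\Lambda|\ge L_0$ and integers $1\le k\le L^{\zeta/2}$,
\[
\PP\Bigl(\sup_{\Phi,\Phi'}|E_0(\Phi)-E_0(\Phi')|>\ee^{-L^\zeta/k}\Bigr)\le L^{-k}.
\]
\item For every interval $I\subset\Lambda$,
\[
\E\Bigl(\sup_\psi\Var_\psi(N_I)\Bigr)\le C,
\]
where $\Var_\psi$ is the quantum variance in the ground state $\psi$.
\end{enumerate}
\end{thm}

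Part (a) is Kohn's criterion \cite{Ko}. In a metal the energy varies by an amount of order $1/L$, and the variance in (b) grows like $\log|I|$.

Theorem~\ref{T1} is proved in Section~\ref{sec:main} and Theorem~\ref{T2} in Section~\ref{sec:T2}. In Section~\ref{sec:strong} we verify (A4) at strong disorder. In Section~\ref{sec:dilute} we verify it at any disorder when the chemical potential is near the bottom of the spectrum. In both regimes $\zeta_0$ can be brought arbitrarily close to $1$, and both apply to \eqref{hubbard} with thresholds independent of $U\ge0$. Two elementary estimates are proved in the appendix.

\subsection{Remarks}

Several ingredients have precedents besides \cite{BNSS}.
\begin{enumerate}[(i)]
\item The competition between weak links and charging energies underlies the renormalization scheme of \cite{AKPR}. Rare insulating regions were used rigorously in \cite{DGHP} to bound heat conduction.
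\item Concavity in a random field is the tool of Aizenman and Wehr \cite{AWe}. Our Lemma~\ref{average} combines it with Minty's change of variables \cite{Mi}. It plays the part of the multi-level Wegner estimates of one-particle theory \cite{CGK}.
\item Completely positive maps were combined with the variational principle in \cite{BDDF}, as they are in Lemma~\ref{barrier}. Proposition~\ref{agmon} is an estimate of Agmon's type \cite{Ag}.
\end{enumerate}

We do not obtain pure exponential decay, although we expect it. The results concern the grand canonical ground state and say nothing about positive temperature. One dimension is essential, because a single barrier has to separate space.

\section{Localization of charge between barriers}\label{sec:main}

In this section we prove Theorem~\ref{T1}. Constants $C$ depend only on the parameters listed there, and $L$ is always large in terms of these parameters. Fix $\zeta'\in(\zeta,\zeta_0)$ and set
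\begin{equation}\label{param}
\ell=\lceil 7m^{-1}\log L\rceil,\qquad \varepsilon=L^{-13},\qquad
\delta=L^{-10},\qquad \nu=\lceil L^{\zeta'}\rceil .
\end{equation}
In particular $\ell>r$. We abbreviate $\scal{A}_\varphi=\scal{\varphi,A\varphi}$ and
\[
\cE(\varphi)=\scal{H-E_0}_\varphi .
\]

We begin with the averaging estimate.

\begin{Def*}
A set $J\subset\Lambda$ is \emph{$(k,\eta)$-resonant} if there are unit vectors $\varphi_0,\dots,\varphi_k$ with $\cE(\varphi_i)\le\eta$, and sites $x_1,\dots,x_k\in J$, such that
\[
\Bigl|\det\bigl(\scal{n_{x_j}}_{\varphi_i}-\scal{n_{x_j}}_{\varphi_0}\bigr)_{i,j=1}^k\Bigr|\ge(8|J|)^{-k}.
\]
\end{Def*}

\begin{lem}\label{average}
A non-random set $J$ is $(k,\eta)$-resonant with probability at most $(C|J|^2\sqrt\eta)^k$.
\end{lem}

\begin{proof}
Fix $k$ distinct sites of $J$ and condition on the potential at all other sites. Regard $E_0$ as a function of the remaining variables $v\in\R^k$, and let
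\[
\mathcal K(v)=\bigl\{p\in[0,M]^k:\ E_0(v')\le E_0(v)+\eta+p\cdot(v'-v)\text{ for all }v'\bigr\}.
\]
This set is convex. If $\varphi$ is a unit vector with $\cE(\varphi)\le\eta$, using it as a trial state at $v'$ shows that $(\scal{n_{x_j}}_\varphi)_j\in\mathcal K(v)$. So if these sites witness a resonance, $\mathcal K(v)$ contains a simplex of volume at least $(8|J|)^{-k}/k!$.

By Proposition~\ref{minty} we have $\E\vol\mathcal K\le(C\sqrt\eta)^k$. Now apply Markov's inequality and sum over the at most $|J|^k/k!$ sets of sites.
\end{proof}

\begin{Def*}
An interval $I=[z-\ell,z+\ell]$ is a \emph{barrier} with center $z$ if $h^I\ge\kappa$.
\end{Def*}

\begin{lem}\label{many}
With probability at least $1-\ee^{-\nu}$, a given interval of $L$ sites contains $\nu$ disjoint barriers.
\end{lem}

\begin{proof}
The interval contains $\lfloor L/(2\ell+1)\rfloor$ disjoint candidates. They are barriers independently, each with probability at least $C^{-1}L^{-14\alpha/m}$ by (A4). The mean number of barriers among them is at least $C^{-1}L^{\zeta_0}/\log L\ge8\nu$. Chernoff's bound gives the claim.
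\end{proof}

The next four statements are deterministic. Let $Z$ be the set of centers of a family of disjoint barriers, with $2\le|Z|\le L$, and put
\[
\cN_z=N_{[z-r,z+r]},\qquad \cN=\sum_{z\in Z}\cN_z .
\]
The following many-body Combes--Thomas bound is the only place where the inequality in (A3) is used.

\begin{lem}\label{barrier}
There is a constant $C_1$ such that $\cN\le C_1(H-E_0+\varepsilon)$.
\end{lem}

\begin{proof}
Let $w_x=\ee^{-2m|x-z|}$ if $x$ lies in the barrier with center $z\in Z$, and $w_x=0$ outside these barriers. We remove particles at rate $w_x$. The corresponding generator, acting on operators, is
\[
\cG(A)=\sum_{x,a}w_x\Bigl(c_{x,a}^*Ac_{x,a}-\tfrac12\{c_{x,a}^*c_{x,a},A\}\Bigr).
\]
It has Lindblad form, so for $s\ge0$ the map $\ee^{s\cG}$ preserves positivity and fixes the identity \cite{Li}. The anticommutation relations give
\[
\cG(\dd\Gamma(b))=-\tfrac12\dd\Gamma(wb+bw)
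\]
for every one-particle operator $b$. In particular $\ee^{s\cG}(n_x)=\ee^{-sw_x}n_x$.

By (A3) we have $\cG(W)\le0$. Sum Proposition~\ref{CT} over the barriers and use $|Z|\ee^{-2m\ell}\le\varepsilon$. This yields
\[
\cG(H)\le-\tfrac\kappa2\,\dd\Gamma(w)+C\varepsilon .
\]
Since $H\ge E_0$ and $0\le w\le1$, it follows that
\[
E_0\le\ee^{\cG}(H)=H+\int_0^1\ee^{s\cG}(\cG(H))\,\dd s
\le H-\frac{\kappa}{2\ee}\,\dd\Gamma(w)+C\varepsilon .
\]
Finally, $\cN\le\ee^{2mr}\dd\Gamma(w)$.
\end{proof}

We cut the ring between $z$ and $z+1$ for every $z\in Z$, and call the resulting arcs \emph{cells}. Let $T_z$ be the part of $\dd\Gamma(t)$ which moves a particle to the right across the cut $z$. It involves only sites within distance $r$ of $z$. By (A1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{hop}
|\scal{\varphi',T_z\varphi}|\le\tau\,\|\cN_z^{1/2}\varphi'\|\,\|\cN_z^{1/2}\varphi\| .
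\end{equation}
The operator
\[
H_Z=H-\sum_{z\in Z}(T_z+T_z^*)
\]
conserves the charge of every cell. The cells still interact through $W$.

Fix a ground state $\psi$. A \emph{sector} is a vector $D$ of integers, one for each cell, whose sum is the particle number of $\psi$. We identify it with the corresponding joint eigenspace of the cell charges, which may be trivial. Thus a function of $D$ acts as an operator commuting with every $\cN_z$.

The operator $T_z$ maps the sector $D$ into $D+\partial_z$, where $\partial_z$ has the entry $1$ in the cell to the right of $z$ and $-1$ in the cell to its left. The sectors $D\pm\partial_z$ are the \emph{neighbors} of $D$. Up to multiples, the only linear relation among the $\partial_z$ is $\sum_z\partial_z=0$.

Let $e(D)$ be the minimum of $\scal{H}_\varphi=\scal{H_Z}_\varphi$ over unit vectors in the sector $D$, with $e(D)=\infty$ if there are none. The set of low sectors is
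\[
\cL=\{D:\ e(D)\le E_0+\delta\}.
\]

\begin{lem}\label{dimension}
Suppose that $J$ contains all cells except possibly one, and that $J$ is not $(k,2\delta)$-resonant. Then $\{D:e(D)\le E_0+2\delta\}$ has affine dimension less than $k$.
\end{lem}

\begin{proof}
Otherwise take affinely independent $D^0,\dots,D^k$ in this set, with minimizers $\varphi_0,\dots,\varphi_k$. The total charge is fixed, so the vectors $D^i-D^0$ remain linearly independent when the exceptional cell is omitted. They therefore have a $k\times k$ minor, belonging to cells in $J$, which is a non-zero integer.

Each column of this minor is the sum, over the sites $x$ of one cell, of the columns $(\scal{n_x}_{\varphi_i}-\scal{n_x}_{\varphi_0})_i$. Expanding by multilinearity gives at most $|J|^k$ determinants. One of them has modulus at least $|J|^{-k}$, so $J$ is resonant.
\end{proof}

For $S\subset Z$ we measure the distance between sectors by the amount of charge which has to cross the cuts outside $S$:
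\[
d_S(D,D')=\min\Bigl\{\sum_{z\in Z\setminus S}|j_z|:\ j\in\Z^Z,\ D'-D=\sum_{z\in Z}j_z\partial_z\Bigr\}.
\]
This is an integer-valued pseudometric, and neighbors have distance at most $1$.

\begin{prop}\label{agmon}
The set $\cL$ is not empty. There is a constant $\lambda>0$ such that for every $S\subset Z$ the function $F(D)=d_S(D,\cL)$ satisfies
\[
\|(\ee^{\lambda F}-1)\psi\|^2\le CL^{-3}.
\]
In particular $\|\ee^{\lambda F}\psi\|\le2$.
\end{prop}

\begin{proof}
Let $\varphi$ have the particle number of $\psi$ and no component in $\cL$. By \eqref{hop} and Lemma~\ref{barrier},
\begin{equation}\label{lower}
\delta\|\varphi\|^2\le\scal{H_Z-E_0}_\varphi\le\cE(\varphi)+2\tau\scal{\cN}_\varphi
\le C\bigl(\cE(\varphi)+\varepsilon\|\varphi\|^2\bigr).
\end{equation}
If $\cL$ were empty, we could take $\varphi=\psi$ and obtain $\delta\le C\varepsilon$, which is false for large $L$.

For a real function $f$ of the sector, let $|\nabla f|(D)$ be the maximum of $|f(D')-f(D)|$ over the neighbors $D'$ of $D$. Write $\psi_D$ for the components of $\psi$. Since $H\psi=E_0\psi$,
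\[
\cE(f\psi)=\tfrac12\scal{[f,[H,f]]}_\psi
=-\sum_{z,D}\bigl(f(D+\partial_z)-f(D)\bigr)^2\operatorname{Re}\scal{\psi_{D+\partial_z},T_z\psi_D}.
\]
With \eqref{hop} and $2ab\le a^2+b^2$ this gives
\begin{equation}\label{ims}
\cE(f\psi)\le\tau\scal{|\nabla f|^2\cN}_\psi .
\end{equation}

Take $f=\ee^{\lambda F}-1$, with $\lambda$ defined by $4\tau C_1(\ee^\lambda-1)^2=1$. Then $|\nabla f|^2\le2(\ee^\lambda-1)^2(f^2+1)$. Applying Lemma~\ref{barrier} to $f\psi$ and to $\psi$, we get from \eqref{ims}
\[
\cE(f\psi)\le\tfrac12\bigl(\cE(f\psi)+\varepsilon\|f\psi\|^2+\varepsilon\bigr).
\]
Hence $\cE(f\psi)\le\varepsilon(\|f\psi\|^2+1)$. As $f$ vanishes on $\cL$, \eqref{lower} yields
\[
\delta\|f\psi\|^2\le C\varepsilon(\|f\psi\|^2+1).
\]
The claim follows because $\varepsilon/\delta=L^{-3}$.
\end{proof}

The ground state could still spread along a chain of low sectors. The dimension bound rules this out, once a few cuts are given up.

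\begin{lem}\label{separate}
Suppose that $\cL$ has affine dimension less than $k$, and let $R\ge2$. There is a set $S\subset Z$ with $|S|\le kR$ for which the following holds. Put $F=d_S(\cdot,\cL)$ and $\cC=\{D:F(D)\le R/4\}$. Then there is a map $\pi\colon\cC\to\cL$ such that
\begin{enumerate}[\rm(i)]
\item $d_S(D,\pi D)\le R/4$ for all $D\in\cC$;
\item $\pi D=\pi D'$ whenever $D,D'\in\cC$ are neighbors;
\item if $A=\pi^{-1}(B)$ for some $B\subset\cL$, then $\cE(1_A\psi)\le C_2L\ee^{-\lambda R/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $S=\emptyset$. If some $D,D'\in\cL$ satisfy $0<d_S(D,D')\le R$, add to $S$ the support of a minimizing $j$. This adds at most $R$ cuts.

Let $V_S$ be the real span of the $\partial_z$ with $z\in S$. Before this step $D'-D\notin V_S$. Indeed, real coefficients supported in $S$ would differ from $j$ by a constant. They would thus be integers, as $S\ne Z$, and we would have $d_S(D,D')=0$. After the step $D'-D\in V_S$. So each step raises the dimension of $V_S\cap\operatorname{span}(\cL-\cL)$, and the procedure ends after fewer than $k$ steps.

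Now any two points of $\cL$ have distance $0$ or more than $R$. Choose one representative in each class of points at distance $0$. For $D\in\cC$, all points of $\cL$ within distance $R/4$ of $D$ belong to one class. Let $\pi D$ be its representative. Then (i) holds, and (ii) follows from $d_S(\pi D,\pi D')\le R/2+1\le R$.

By (ii), $|\nabla1_A|(D)$ vanishes unless $D$ or one of its neighbors is outside $\cC$, and in that case $F(D)>R/4-1$. Thus (iii) follows from \eqref{ims}, the bound $\cN\le CL$ and Proposition~\ref{agmon}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $J=J_-\cup X\cup J_+$ and
\[
R=\lfloor\nu/(4k)\rfloor,\qquad \eta=C_2L\ee^{-\lambda R/4}.
\]
Since $k\le L^{\zeta/2}$, we have
\begin{equation}\label{Rlarge}
R\ge\tfrac18L^{\zeta'-\zeta}\,\frac{L^\zeta}{k}\ge\tfrac18L^{\zeta'-\zeta}\,k .
\end{equation}

\subsubsection*{Step 1}
Consider the event that $J_-$ and $J_+$ each contain $\nu$ disjoint barriers, and that $J$ is neither $(k,2\delta)$-resonant nor $(1,\eta)$-resonant. By Lemmas~\ref{average} and~\ref{many} and by \eqref{Rlarge}, its complement has probability at most
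\[
2\ee^{-\nu}+(CL^{-3})^k+CL^{5/2}\ee^{-\lambda R/8}\le L^{-k}.
\]
Resonance is defined without reference to the barriers, so no independence is needed here. We work on this event from now on.

Let $Z$ consist of the $2\nu$ centers, and let $\psi$ be any ground state. By Lemma~\ref{dimension} we may apply Lemma~\ref{separate}. We obtain $S$, $\cC$ and $\pi$, with $|S|\le\nu/4$.

\subsubsection*{Step 2}
Put $\nu'=\lceil\nu/2\rceil$. Choose distinct cuts $z_1^\pm,\dots,z_{\nu'}^\pm$ in $(Z\setminus S)\cap J_\pm$, and set
\[
Y=\frac1{\nu'}\sum_{i=1}^{\nu'}N_{(z_i^-,z_i^+]}=\sum_x\phi(x)n_x .
\]
Here $0\le\phi\le1$, with $\phi=1$ on $X$ and $\phi=0$ outside $J$. The operator $Y$ is a function of the sector. Adding $\sum_zj_z\partial_z$ to $D$ changes $N_{(z,z']}$ by $j_z-j_{z'}$, so
\[
|Y(D)-Y(D')|\le d_S(D,D')/\nu' .
\]
As $R\le\nu'/2$, Lemma~\ref{separate}(i) gives
\begin{equation}\label{Yclose}
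|Y(D)-Y(\pi D)|\le\tfrac18\qquad\text{for }D\in\cC .
\end{equation}

\subsubsection*{Step 3}
We show that $Y$ is concentrated near $y=\scal{Y}_\psi$. Let
\[
A_\pm=\{D\in\cC:\ \pm(Y(\pi D)-y)\ge\tfrac14\}.
\]
Suppose that $\|1_{A_+}\psi\|^2\ge\ee^{-\lambda R/4}$, and let $\varphi$ be the normalization of $1_{A_+}\psi$. Then $\cE(\varphi)\le\eta$ by Lemma~\ref{separate}(iii), and $\scal{Y}_\varphi\ge y+\frac18$ by \eqref{Yclose}. Hence $|\scal{n_x}_\varphi-\scal{n_x}_\psi|\ge(8|J|)^{-1}$ for some $x\in J$. This makes $J$ $(1,\eta)$-resonant, contrary to Step~1. The same argument applies to $A_-$.

Let $\Pi$ be the spectral projection of $Y$ for the interval $(y-\frac12,y+\frac12)$. By \eqref{Yclose} it equals $1$ on $\cC\setminus(A_+\cup A_-)$. With Proposition~\ref{agmon} we conclude that
\[
\|(1-\Pi)\psi\|^2\le4\ee^{-\lambda R/2}+2\ee^{-\lambda R/4}\le6\ee^{-\lambda R/4}.
\]

\subsubsection*{Step 4}
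Every $O$ admitted in the definition of $\Theta$ satisfies $[Y,O]=qO$ with $|q|\ge1$. Therefore $\Pi O\Pi=0$, and by \eqref{Rlarge}
\[
|\scal{\psi,O\psi}|\le2\|(1-\Pi)\psi\|\le5\ee^{-\lambda R/8}\le\ee^{-L^\zeta/k}.
\]
This proves \eqref{main}. For \eqref{mean} take $X=\{x\}$, $L=|x-y|-1$ and $k=\lfloor L^{\zeta/2}\rfloor$, and use $\Theta\le1$. Bounded distances are absorbed in $C$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{sec:T2}

\begin{proof}[Proof of \textup{(a)}]
Let $L=|\Lambda|$ and keep the parameters above. With probability at least $1-L^{-k}$, the ring contains $\nu$ disjoint barriers and is not $(k,2\delta)$-resonant at flux zero. Assume this, let $Z$ be the set of the $\nu$ centers, and fix $z_0\in Z$.

A gauge transformation $\exp(\pm\ii\Phi N_I)$, for a suitable interval $I$, moves the flux to the cut $z_0$ and leaves $W$ unchanged. So we may define $H(\Phi)$ by replacing $T_{z_0}$ with $\ee^{\ii\Phi}T_{z_0}$. The barriers remain barriers, since the flux can be gauged away on each of them. The operator $H_Z$, and with it $e(D)$, does not depend on $\Phi$.

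Using a ground state of $H(0)$ as a trial state, \eqref{hop} and Lemma~\ref{barrier} give
\[
E_0(\Phi)\le E_0(0)+4\tau C_1\varepsilon\le E_0(0)+\delta .
\]
Let $\psi$ be a ground state of $H(\Phi)$. Its low sectors satisfy $e(D)\le E_0(0)+2\delta$. By Lemma~\ref{dimension} for $H(0)$, whose proof works for any total charge, they have affine dimension less than $k$. Apply Lemma~\ref{separate} to $H(\Phi)$ and $\psi$, and note that $|Z\setminus S|\ge3\nu/4>R/2+1$.

For $D\in\cC$ choose $j(D)\in\Z^Z$ with
\[
D-\pi D=\sum_zj_z(D)\partial_z,\qquad \sum_{z\notin S}|j_z(D)|\le R/4 .
\]
Suppose that $D$ and $D+\partial_z$ both lie in $\cC$, and let $1_z\in\Z^Z$ be the unit vector at $z$. By Lemma~\ref{separate}(ii), $j(D+\partial_z)-j(D)-1_z$ is a constant integer vector. Its $\ell^1$-norm on $Z\setminus S$ is at most $R/2+1$, so it vanishes.

Consequently the phase $G(D)=\exp(\ii(\Phi'-\Phi)j_{z_0}(D))$ satisfies
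\[
1_\cC\,G^*H(\Phi')G\,1_\cC=1_\cC H(\Phi)1_\cC .
\]
We use $G1_\cC\psi$ as a trial state for $H(\Phi')$. Its squared norm is at least $\frac12$ by Proposition~\ref{agmon}. Lemma~\ref{separate}(iii) with $A=\cC$ gives
\[
E_0(\Phi')\le E_0(\Phi)+2C_2L\ee^{-\lambda R/2}\le E_0(\Phi)+\ee^{-L^\zeta/k}.
\]
Since $\Phi$ and $\Phi'$ were arbitrary, (a) follows.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Let $\sigma(z,z')=\sup_\psi\Var_\psi(N_{(z,z']})^{1/2}$. The total charge of $\psi$ is definite, so $\sigma$ is symmetric and obeys the triangle inequality.

For $L_0\le2^i\le|\Lambda|/2$, let $z_i(x)$ be the center of the first barrier of scale $L=2^i$ contained in $(x+2^i,x+2^{i+1}]$. If there is none, put $z_i(x)=x+2^{i+1}$. A barrier of one scale contains a barrier of every smaller scale with the same center.

It suffices to treat $I=(x,y]$ with $L_0\le|I|\le|\Lambda|/16$. Shorter intervals are trivial, and longer ones are unions of boundedly many intervals already covered. Let $i_0$ and $i_1$ be minimal with $2^{i_0}\ge L_0$ and $2^{i_1}\ge|I|$. Consider the chain
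\[
x,\ z_{i_0}(x),\ z_{i_0+1}(x),\ \dots,\ z_{i_1+2}(x),\ z_{i_1}(y),\ z_{i_1-1}(y),\ \dots,\ z_{i_0}(y),\ y .
\]
For its first and last link we have $\sigma\le C$.

Let $z,z'$ be any other pair of consecutive terms, let $i$ be the smaller of their indices, and put $L=2^i$. The two points are chosen from disjoint windows inside a non-random interval $J$ of length at most $8L$. By Lemmas~\ref{average} and~\ref{many}, with probability at least $1-CL^{-3}$ both are centers of barriers and $J$ is not $(1,2\delta)$-resonant.

In that case take $Z=\{z,z'\}$. For each ground state $\psi$, Lemma~\ref{dimension} shows that $\cL$ is a single sector. By Proposition~\ref{agmon} with $S=\emptyset$, the weight of $\psi$ outside this sector is at most $CL^{-3}$. Since $J$ holds at most $8ML$ particles, we obtain
\[
\E\,\sigma(z,z')^2\le CL^2\cdot L^{-3}=C2^{-i}.
\]
The triangle inequality in $L^2(\PP)$ now gives
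\[
(\E\,\sigma(x,y)^2)^{1/2}\le C+C\sum_{i\ge0}2^{-i/2}.\qedhere
\]
\end{proof}

\section{Localization at strong disorder}\label{sec:strong}

We keep the potential fixed and let the hopping be small. The interaction may now have the form
\begin{enumerate}[{(B}1)]
\item $W=W_++\sum_{X\subset\Lambda}W_X$. Here $W_+$ is a function of the $n_x$ which is non-decreasing in each variable. Each $W_X$ is a self-adjoint polynomial in the fermion operators on $X$ which commutes with all $n_x$, and
\[
2M\sup_x\sum_{X\ni x}\|W_X\|\le b .
\]
\end{enumerate}
The terms $W_X$ may describe attraction or spin exchange. There is no bound on $W_+$.

\begin{thm}\label{T3}
Assume \emph{(A1)} and \emph{(B1)}. Let the $v_x$ be i.i.d., satisfy \emph{(A2)}, and have $\PP(v_x>b)>0$. For every $\zeta\in(0,1)$ there is $\tau_0>0$, depending only on $\zeta$, $r$, $b$ and the law of $v_x$, such that the conclusions of Theorems~\ref{T1} and~\ref{T2} hold for $\tau\le\tau_0$.
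\end{thm}

\begin{proof}
The terms $W_X$ are even, so those with $x\notin X$ commute with $c_{x,a}$. The self-adjoint operator
\[
\sum_{X\ni x}\sum_ac_{x,a}^*[W_X,c_{x,a}]
\]
has norm at most $b$ and vanishes on the kernel of $n_x$. It is therefore at most $bn_x$. As $\sum_ac_{x,a}^*[N,c_{x,a}]=-n_x$, the interaction $W+bN$ satisfies (A3). We compensate by replacing $v_x$ with $v_x-b$, which at most doubles $K$.

Choose $\kappa>0$ with $p=\PP(v_x-b\ge2\kappa)\in(0,1)$. If $\tau\le\kappa$, then $h^I\ge\kappa$ with probability at least $p^{|I|}$. Thus $\alpha=\log(1/p)$ is independent of $\tau$, while $m\to\infty$ as $\tau\to0$. So (A4) holds with $\zeta_0>\zeta$ for small $\tau$.
\end{proof}

\begin{rem*}
For the model \eqref{hubbard} with $U\ge0$ we have $b=0$. The theorem applies whenever $\PP(\omega_x>\mu)>0$, with a threshold for $t$ which is independent of $U$. By the particle-hole transformation it also applies whenever $\PP(\omega_x<\mu-U)>0$. The only values of $\mu$ left out are those for which every site is singly occupied at $t=0$, that is, the Mott plateau. For Gaussian disorder no value is left out.
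\end{rem*}

\section{The dilute gas at arbitrary disorder}\label{sec:dilute}

We now place the chemical potential near the bottom of the one-particle spectrum. This is the many-body counterpart of the fluctuation boundary regime of \cite{BNSS}.

\begin{enumerate}[{(D}1)]
\item The hopping satisfies (A1) and is a graph Laplacian,
\[
\scal{u,tu}=\sum_{\{x,y\}}\gamma_{xy}|u_x-u_y|^2,\qquad\gamma_{xy}\ge0,\quad\gamma_{x,x+1}\ge1 .
\]
\item $v_x=\omega_x-\mu$, where the $\omega_x\ge0$ are i.i.d.\ and satisfy (A2).
\end{enumerate}
The disorder may be arbitrarily weak.

\begin{thm}\label{T4}
Assume \emph{(D1)}, \emph{(D2)} and \emph{(A3)}. For every $\zeta\in(0,1)$ there is $\mu_0>0$, independent of $W$ and $\Lambda$, such that the conclusions of Theorems~\ref{T1} and~\ref{T2} hold for all $\mu\le\mu_0$.
\end{thm}

\begin{proof}
Choose $\beta>0$ with $p=\PP(\omega_x\ge\beta)\in(0,1)$, and an integer $s\ge1/\beta$. Let $B$ be a block of $s$ consecutive sites which contains a site $y$ with $\omega_y\ge\beta$. Write $\|\nabla u\|_B^2$ for the sum of $|u_{x+1}-u_x|^2$ over the bonds inside $B$. For $x\in B$ we have $|u_x|^2\le2|u_y|^2+2s\|\nabla u\|_B^2$, and hence
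\[
\sum_{x\in B}|u_x|^2\le2s^2\bigl(\omega_y|u_y|^2+\|\nabla u\|_B^2\bigr).
\]

We may assume $|\Lambda|\ge2s$, because smaller rings are absorbed in the constants. An interval $I$ with $|I|\le|\Lambda|/2$ is then covered by $\lceil|I|/s\rceil$ disjoint blocks. If each of them contains a site with $\omega_y\ge\beta$, then $h^I\ge(2s^2)^{-1}-\mu$. With $\mu_0=\kappa=(4s^2)^{-1}$ and $\mu\le\mu_0$ this gives
\[
\PP(h^I\ge\kappa)\ge\bigl(1-(1-p)^s\bigr)^{|I|/s+1}.
\]
So we can take $\alpha=-s^{-1}\log(1-(1-p)^s)$. On the other hand $m\ge c/s$, with $c>0$ depending only on $r$ and $\tau$. Therefore $\alpha/m\to0$ as $s\to\infty$, and (A4) holds with $\zeta_0>\zeta$ for large $s$.
\end{proof}

\begin{rem*}
These ground states have positive density. Suppose that $0$ is in the support of $\omega_x$, that $\mu>0$, and that $W$ is a repulsive pair interaction of finite range. A sufficiently long interval on which $\omega_x<\mu/4$ carries a one-particle state of energy below $-\mu/2$. Such intervals have positive density. Placing one particle in each member of a well separated family of them gives $E_0\le-c|\Lambda|$, with probability tending to one as $|\Lambda|\to\infty$. Since $H\ge-\mu N$, every ground state then has at least $c|\Lambda|/\mu$ particles.
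\end{rem*}

\appendix
\section{Two auxiliary estimates}

\subsection{A Combes--Thomas inequality}

\begin{prop}\label{CT}
Let $I=[z-\ell,z+\ell]$ satisfy $h^I\ge\kappa$, and let $w_x=\ee^{-2m|x-z|}1_I(x)$. Then
\[
\tfrac12\dd\Gamma(wh+hw)\ge\tfrac\kappa2\,\dd\Gamma(w)-C\ee^{-2m\ell}.
\]
\end{prop}

\begin{proof}
Write $w=g^2$ with $g\ge0$. Then
\[
\tfrac12(wh+hw)=ghg+Q,\qquad Q_{xy}=\tfrac12(g_x-g_y)^2t_{xy},
\]
and $ghg\ge\kappa w$. For $x,y\in I$ with $|x-y|\le r$ we have
\[
\tfrac12(g_x-g_y)^2\le(\cosh(mr)-1)\,g_xg_y .
\]
By Schur's test and the definition of $m$, the compression of $Q$ to $I$ is at least $-\frac\kappa2w$.

The rest of $Q$ connects $I$ with its complement. It is supported on at most $4r$ sites and has norm at most $\tau\ee^{-2m(\ell-r)}$. Its second quantization therefore has norm at most $4rM\tau\ee^{-2m(\ell-r)}$. The claim follows because $\dd\Gamma$ preserves operator inequalities.
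\end{proof}

\subsection{A volume bound for approximate gradients}

\begin{prop}\label{minty}
Let $E\colon\R^k\to\R$ be continuous, let $\eta>0$, and put
\[
\mathcal K(v)=\bigl\{p\in[0,M]^k:\ E(v')\le E(v)+\eta+p\cdot(v'-v)\text{ for all }v'\bigr\}.
\]
If the components of $v$ satisfy \emph{(A2)}, then
\[
\E\vol\mathcal K(v)\le\bigl((M+1)K\sqrt{2\eta}\,\bigr)^k .
\]
\end{prop}

\begin{proof}
The set of pairs $(v,p)$ with $p\in\mathcal K(v)$ is closed, hence measurable. If $(v,p)$ and $(v',p')$ are two such pairs, adding the defining inequalities gives
\[
(p-p')\cdot(v-v')\le2\eta .
\]
Substitute $v=u+p$. For fixed $u$ the last inequality reads $\|p-p'\|_2^2\le2\eta$. Thus $\{p:p\in\mathcal K(u+p)\}$ lies in a cube of side $\sqrt{2\eta}$, and
\begin{align*}
\E\vol\mathcal K(v)&=\iint1_{\{p\in\mathcal K(u+p)\}}\prod_{i=1}^k\rho_i(u_i+p_i)\,\dd p\,\dd u\\
&\le(2\eta)^{k/2}\prod_{i=1}^k\int_\R\sup_{0\le s\le M}\rho_i(u+s)\,\dd u .
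\end{align*}
By (A2), each of the last integrals is at most $(M+1)K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton University Press, 1982.

\bibitem{AWa} M.~Aizenman and S.~Warzel, Localization bounds for multiparticle systems, \emph{Comm. Math. Phys.} \textbf{290} (2009).

\bibitem{AWe} M.~Aizenman and J.~Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} \textbf{130} (1990).

\bibitem{AKPR} E.~Altman, Y.~Kafri, A.~Polkovnikov and G.~Refael, Phase transition in a system of one-dimensional bosons with strong disorder, \emph{Phys. Rev. Lett.} \textbf{93} (2004), 150402.

\bibitem{BDDF} S.~Bachmann, W.~De Roeck, B.~Donvil and M.~Fraas, Stability of invertible, frustration-free ground states against large perturbations, \emph{Quantum} \textbf{6} (2022); arXiv:2110.11194.

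\bibitem{BNSS} A.~Boutet de Monvel, S.~Naboko, P.~Stollmann and G.~Stolz, Localization near fluctuation boundaries via fractional moments and applications, \emph{J. Anal. Math.} \textbf{100} (2006).

\bibitem{CS} V.~Chulaevsky and Y.~Suhov, Multi-particle Anderson localisation: induction on the number of particles, \emph{Math. Phys. Anal. Geom.} \textbf{12} (2009).

\bibitem{CGK} J.-M.~Combes, F.~Germinet and A.~Klein, Generalized eigenvalue-counting estimates for the Anderson model, \emph{J. Stat. Phys.} \textbf{135} (2009).

\bibitem{DGHP} W.~De Roeck, L.~Giacomin, F.~Huveneers and O.~Prosniak, Absence of normal heat conduction in an interacting disordered quantum chain, preprint (2024).

\bibitem{EK} A.~Elgart and A.~Klein, Many-body localization for the random XXZ spin chain in fixed energy intervals, arXiv:2602.01441.

\bibitem{Fi} D.~S.~Fisher, Random antiferromagnetic quantum spin chains, \emph{Phys. Rev. B} \textbf{50} (1994), 3799.

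\bibitem{FA} L.~Fleishman and P.~W.~Anderson, Interactions and the Anderson transition, \emph{Phys. Rev. B} \textbf{21} (1980), 2366.

\bibitem{GS} T.~Giamarchi and H.~J.~Schulz, Anderson localization and interactions in one-dimensional metals, \emph{Phys. Rev. B} \textbf{37} (1988), 325.

\bibitem{Im} J.~Z.~Imbrie, On many-body localization for quantum spin chains, \emph{J. Stat. Phys.} \textbf{163} (2016).

\bibitem{KP} A.~Klein and J.~F.~Perez, Localization in the ground-state of the one dimensional X--Y model with a random transverse field, \emph{Comm. Math. Phys.} \textbf{128} (1990).

\bibitem{KV} F.~Klopp and N.~A.~Veniaminov, Interacting electrons in a random medium: a simple one-dimensional model, preprint (2014).

\bibitem{Ko} W.~Kohn, Theory of the insulating state, \emph{Phys. Rev.} \textbf{133} (1964), A171.

\bibitem{Li} G.~Lindblad, On the generators of quantum dynamical semigroups, \emph{Comm. Math. Phys.} \textbf{48} (1976).

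\bibitem{Ma} V.~Mastropietro, Localization in interacting fermionic chains with quasi-random disorder, \emph{Comm. Math. Phys.} \textbf{351} (2017); arXiv:1604.08264.

\bibitem{MS} R.~Matos and J.~Schenker, Localization and IDS regularity in the disordered Hubbard model within Hartree--Fock theory, \emph{Comm. Math. Phys.} \textbf{382} (2021).

\bibitem{Mi} G.~J.~Minty, Monotone (nonlinear) operators in Hilbert space, \emph{Duke Math. J.} \textbf{29} (1962).

\bibitem{SW} R.~Seiringer and S.~Warzel, Decay of correlations and absence of superfluidity in the disordered Tonks--Girardeau gas, \emph{New J. Phys.} \textbf{18} (2016); arXiv:1512.05282.

\end{thebibliography}

\end{document}
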